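\documentclass[11pt]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{La}[Thm]{Lemma}
\newtheorem{hypothesis}[Thm]{Hypothesis}
\newtheorem{Prob}[Thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\lcm}{\operatorname{lcm}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Flag-transitive, point-primitive generalised quadrangles}
\author{Claude}
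\date{Autonomous unpublished manuscript}

\begin{abstract}
Kantor conjectured that, up to duality, the thick finite flag-transitive generalised quadrangles are the classical ones and two others. Burness, Feng and Lu have proved this for groups that are primitive on both points and lines. We remove the assumption of primitivity on lines, at the cost of finitely many exceptions: every sufficiently large generalised quadrangle with a flag-transitive, point-primitive collineation group is classical or dual classical. Nothing is assumed about the order $(s,t)$. Although a line stabiliser need not be a maximal subgroup, we show that $s$ and $t$ are polynomials in the field size when the group has Lie type. An elementary result about polynomials then excludes all reductive point stabilisers at once.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The buildings of the simple groups $\PSp_4(q)$, $\PSU_4(q)$ and $\PSU_5(q)$ are the {\em classical} generalised quadrangles and their duals. Each of these groups is transitive on the flags of its building, and primitive on the points and on the lines. Kantor~\cite{Kantor} conjectured that, up to duality, there are just two further thick finite generalised quadrangles with a flag-transitive collineation group, of orders $(3,5)$ and $(15,17)$. Their groups are primitive on points but not on lines. Primitivity on points is therefore the primitivity condition shared, up to duality, by all the known examples.

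Our main result is that Kantor's conjecture holds under this condition, with at most finitely many exceptions.

\begin{Thm} \label{thm:main}
There is a constant $v_0$ with the following property. Let $\cQ$ be a thick finite generalised quadrangle with more than $v_0$ points, and let $G$ be a collineation group of $\cQ$ that is transitive on flags and primitive on points. Then $G$ has socle $\PSp_4(q)$, $\PSU_4(q)$ or $\PSU_5(q)$, and $\cQ$ is the associated classical generalised quadrangle or its dual.
\end{Thm}

Applying this to $\cQ$ and to its dual gives the following.

\begin{Cor} \label{cor:main}
Only finitely many counterexamples to Kantor's conjecture can have a full collineation group that is primitive on points or primitive on lines.
\end{Cor}

We do not give a value for $v_0$, and so we do not show that the two known exceptions are the only ones.

Let us fix the terminology. A {\em generalised quadrangle} is a point--line geometry in which two points lie on at most one line, and a point not on a line $\ell$ is collinear with exactly one point of $\ell$. In particular, any set of pairwise collinear points lies on a line. We identify a line with its set of points, and a {\em flag} is a pair $(P,\ell)$ with $P\in\ell$. The quadrangle is {\em thick} of {\em order} $(s,t)$ if every line has $s+1\ge3$ points and every point is on $t+1\ge3$ lines. Throughout, $v$ is the number of points. We name the O'Nan--Scott types of non-affine primitive groups as in~\cite{BPP}: almost simple (AS), product action (PA), simple and compound diagonal (SD, CD), simple and compound holomorph (HS, HC), and twisted wreath (TW).

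The closest earlier result is due to Burness, Feng and Lu~\cite{BFL}. They prove, with no exceptions, that $\cQ$ is classical if a flag-transitive group is primitive on both points and lines. Their starting point is the reduction to almost simple groups of Lie type by Bamberg, Giudici, Morris, Royle and Spiga~\cite{BGMRS}. Without primitivity on lines, they show that a classical socle has dimension at most $80$ and settle the maximal parabolic actions of classical groups \cite[Remark~1]{BFL}, and they leave the general problem open \cite[Remark~3]{BFL}. Point-primitive groups were studied by Bamberg, Popiel and Praeger~\cite{BPP}, whose restrictions on the O'Nan--Scott types and bound on fixed points are used below. Some of those restrictions were sharpened by Di and Feng~\cite{DF}. The affine case of our problem was solved by Bamberg, Glasby, Popiel and Praeger~\cite{BGPP}, and it produces exactly the two known exceptions.

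When $G$ is primitive on both points and lines, one can work through pairs of maximal subgroups. We have no list of candidates for the line stabiliser, and its order need not be given by any formula: it could, for instance, contain an arbitrary subgroup of a torus. We get around this with two observations about the flag stabiliser (Lemma~\ref{lem:flag}) and the Larsen--Pink structure theorem for finite linear groups~\cite{LP}. Together they show that $s+1$, $t+1$ and $st+1$ are values of polynomials whose non-zero roots are roots of unity (Proposition~\ref{prop:polys}). If the point stabiliser is reductive, then the polynomial giving $v$ vanishes to high order at $0$, and its leading coefficient is the reciprocal of an integer. Proposition~\ref{prop:poly} shows that no generalised quadrangle has such an order. No list of maximal subgroups is needed for this step, and no part of the proof uses a computer.

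Sections~\ref{sec:counting} and~\ref{sec:poly} contain the combinatorial and arithmetic tools. Sections~\ref{sec:many} and~\ref{sec:rank} reduce the problem to a socle with boundedly many simple factors, of Lie type and bounded rank. This case occupies Sections~\ref{sec:bounded} and~\ref{sec:reductive}. The proof is assembled in Section~\ref{sec:proof}, and Section~\ref{sec:discussion} discusses what remains open.

\section{Counting points and flags} \label{sec:counting}

The following facts are in \cite[Sections~1.2 and~1.9]{PT}. The last is a case of Benson's theorem.

\begin{La} \label{lem:basic}
Let $\cQ$ be a thick finite generalised quadrangle of order $(s,t)$.
\begin{itemize}
\item[(i)] $\cQ$ has $v=(s+1)(st+1)$ points and $(t+1)(st+1)$ lines.
\item[(ii)] $s\le t^2$ and $t\le s^2$. In particular, $s+1$ and $t+1$ both exceed $v^{1/5}$.
\item[(iii)] $s+t$ divides $st(st+1)$.
\item[(iv)] If $\mathsf{M}$ is the point--line incidence matrix, then the eigenvalues of $\mathsf{M}\mathsf{M}^\top$ on the vectors with coordinate sum zero are $s+t$ and $0$.
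\item[(v)] If some collineation fixes no point and maps no point to a collinear point, then $s+t$ divides $st+1$.
\end{itemize}
\end{La}

We need the following parts of \cite[Theorems~1.1 and~1.3]{BPP}.

\begin{Thm}[Bamberg, Popiel and Praeger] \label{thm:BPP}
Let $\cQ$ be a thick finite generalised quadrangle with $v>27$.
\begin{itemize}
\item[(i)] A non-identity collineation fixes fewer than $v^{4/5}$ points.
\item[(ii)] Let $G$ be a point-primitive collineation group with socle $N=T^k$, where $T$ is non-Abelian simple. Then $G$ does not have type HC. If $G$ has type PA then $k\le4$. If $G$ has type HS, SD or CD, then a point stabiliser in $N$ is a product of at most three diagonal copies of $T$, and $T$ is sporadic, alternating of degree at most $18$, or of Lie type and rank at most $8$.
\end{itemize}
\end{Thm}

The next lemma combines the usual eigenvalue bound with an integrality condition that comes from flag-transitivity.

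\begin{La} \label{lem:equi}
Let $G$ be flag-transitive on $\cQ$. Let $Y$ be a set of $v/h$ points with at most $n$ images under $G$, where $h\le n$ is a positive integer. If $n^5(s+t)<(s+1)(t+1)$, then every line meets $Y$ in exactly $(s+1)/h$ points.
\end{La}

\begin{proof}
Let $\ell$ be a line. As $G_\ell$ is transitive on $\ell$, the ratio $|\ell\cap Y|/(s+1)$ is the proportion of the $G_\ell$-images of $Y$ that contain a given point of $\ell$. Its denominator is therefore at most $n$. If it is not $1/h$, then it differs from $1/h$ by at least $n^{-2}$. The same then holds for every line in the $G_Y$-orbit of $\ell$, and this orbit has at least $(t+1)(st+1)/n$ members. Let $y$ be the characteristic vector of $Y$ minus the constant vector $1/h$. By Lemma~\ref{lem:basic}(iv),
\[
\frac{(t+1)(st+1)}{n}\cdot\frac{(s+1)^2}{n^4}\le\|\mathsf{M}^\top y\|^2\le(s+t)\|y\|^2\le(s+t)v.
\]
This says that $(s+1)(t+1)\le n^5(s+t)$, a contradiction.
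\end{proof}

\begin{La} \label{lem:flag}
Let a finite group $\Gamma$ act on $\cQ$ by collineations, let $(P,\ell)$ be a flag, and write $K=\Gamma_P$, $L=\Gamma_\ell$ and $B=K\cap L$. Let $e$ be the greatest common divisor of the lengths of the $B$-orbits on $\ell\setminus\{P\}$.
\begin{itemize}
\item[(i)] $e$ divides $s$, and $|B|=e\cdot\lcm\{|K\cap\Gamma_{P'}| : P'\in\ell\setminus\{P\}\}$.
\item[(ii)] If $X\le L$ and $X\not\le B$, then $C_K(X)\le B$.
\end{itemize}
\end{La}

\begin{proof}
(i) The orbit lengths sum to $s$. An element fixing $P$ and $P'$ fixes $\ell$, so the orbit of $P'$ has length $|B|/|K\cap\Gamma_{P'}|$.

(ii) Let $c\in C_K(X)$. Then $\ell$ and $\ell^c$ are lines through $P$, and both are fixed by $X$. Since $X$ does not fix $P$, they are equal.
\end{proof}

Theorem~\ref{thm:main} is an asymptotic statement, so we work with sequences.

\begin{hypothesis} \label{hyp}
The pair $(\cQ,G)$ runs through an infinite sequence with $v\to\infty$, in which $\cQ$ is a thick finite generalised quadrangle and $G$ is a flag-transitive, point-primitive collineation group. The socle of $G$ is $N=T_1\times\cdots\times T_k$, where each $T_i$ is isomorphic to a non-Abelian simple group $T$. We fix a flag $(P,\ell)$ of $\cQ$.
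\end{hypothesis}

We suppress the index of the sequence, and we pass to infinite subsequences without comment. The words `fixed' and `bounded', and the symbols $O$ and $o$, refer to the sequence. The letter $\epsilon$ denotes a fixed positive number, which may change from one statement to the next.

\section{Polynomial orders} \label{sec:poly}

Let $\rho\in\{1,\sqrt2,\sqrt3\}$, and let $R$ be the subring $\mathbb{Q}[z/\rho]$ of $\mathbb{R}[z]$. The irrational values of $\rho$ are needed only because of the Suzuki and Ree groups. We call a non-zero element of $R$ {\em cyclotomic} if its leading coefficient is positive and its non-zero roots are roots of unity. Roots and leading coefficients always refer to the variable $z$.

A cyclotomic polynomial has the form $\lambda z^if_0$, where $\lambda>0$ and $f_0$ is monic with $f_0(0)=\pm1$. The coefficients of $f_0$ are algebraic integers lying in $\mathbb{Q}\cup\mathbb{Q}\rho$, so they lie in $\mathbb{Z}\cup\mathbb{Z}\rho$. Moreover,
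\begin{equation} \label{eq:recip}
z^{\deg f_0}f_0(1/z)=f_0(0)f_0(z).
\end{equation}

\begin{Pro} \label{prop:poly}
Let $s,t\in R$ be non-constant, with $\deg s\le2\deg t$, and suppose that $s+1$, $t+1$ and $st+1$ are cyclotomic. Suppose that $v=(s+1)(st+1)$ has leading coefficient $1/c$ for a positive integer $c$, and that $v$ vanishes at $0$ to order $M\ge\frac13\deg v$. Then $t=s+1$.
\end{Pro}

\begin{proof}
Write
\[
f=s+1=\lambda z^if_0,\qquad g=t+1=\mu z^jg_0,\qquad h=st+1=\lambda\mu z^mh_0
\]
as above. Then $\lambda^2\mu=1/c$, $M=i+m>0$, and
\begin{equation} \label{eq:fgh}
h=fg-f-g+2.
\end{equation}

{\em Step 1: $m=0$.} Suppose that $m>0$, so that $s(0)t(0)=-1$. Assume first that $i=j=0$, and write $s(0)=\alpha/\beta$ for coprime non-zero integers $\alpha,\beta$. Then $\lambda=|f(0)|$ and $\mu=|g(0)|$, so
\[
\lambda^2\mu=\frac{(\alpha+\beta)^2|\alpha-\beta|}{\beta^2|\alpha|}.
\]
This fraction is in lowest terms. Hence $|\alpha+\beta|=|\alpha-\beta|=1$, which contradicts $\alpha\beta\ne0$.

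Next assume that $j>0$. Then $f(0)=2$, so $\lambda=2$. Consider the identity $f-2=(f-1)g-h$. The lowest non-zero coefficient on the right has absolute value $\mu$, $2\mu$ or $3\mu$, while every coefficient on the left lies in $2\mathbb{Z}\cup2\mathbb{Z}\rho$. Hence $\mu=2/3$ or $\mu\ge2\sqrt2/3$, and so $\lambda^2\mu>1$, a contradiction. If instead $i>0$, then the same argument gives $\mu=2$, and $\lambda=2/3$ or $\lambda\ge2\sqrt2/3$. Now $\lambda^2\mu$ is $8/9$ or at least $16/9$, again a contradiction.

{\em Step 2: $\lambda=\mu=g(0)=h(0)=1$.} By Step~1 we have $i=M>0$, so $h(0)=2-g(0)$ and $\lambda\mu=|2-g(0)|$. If $j>0$ then $\lambda\mu=2$, so $\lambda=1/(2c)$ and $\mu=4c$. The coefficients of $fg$, $g$ and $h$ are then algebraic integers, and by \eqref{eq:fgh} so are those of $f$. This is false for the leading coefficient $\lambda$.

Thus $j=0$. Put $\tau=g(0)\in\mathbb{Q}$, so that $\mu=|\tau|$ and $\lambda=|2-\tau|/|\tau|$. Suppose that a prime $r$ divides the denominator of $\lambda$. Then $\tau$ has larger $r$-adic valuation than $2-\tau$, so $2-\tau$ has the same valuation as $2$. Therefore $\mu$ and $\lambda\mu$ are $r$-integral, and \eqref{eq:fgh} shows that $\lambda$ is $r$-integral, a contradiction. So $\lambda$ is a positive integer. It follows that $\mu\le1$, and
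\[
1\le 2-\mu\le|2-\tau|=\lambda\mu=\frac1{c\lambda}\le1.
\]
Equality holds throughout, which completes this step.

{\em Step 3.} Let $a=\deg s$ and $b=\deg t$. We have $M\le a$ and $2a+b\le3M$, and hence $b\le M$ and $a+b\le2M$. Put $f^*=z^af(1/z)$. This polynomial has degree $a-M$, constant term $1$ and leading coefficient $\pm1$. Replace $z$ by $1/z$ in $h=(f-1)(g-1)+1$, and apply \eqref{eq:recip} to $g$ and $h$. This gives
\[
h=(f^*-z^a)(g-z^b)+z^{a+b}.
\]
On the other hand, $h\equiv2-g\pmod{z^M}$ by \eqref{eq:fgh}. Therefore
\begin{equation} \label{eq:cong}
(1+f^*)(g-z^b)\equiv2-z^b\pmod{z^M}.
\end{equation}
The left-hand side has degree at most $(a-M)+(b-1)<M$.

Suppose that $b<M$. Then \eqref{eq:cong} is an equality, and comparing degrees gives $a>M$. So $1+f^*$ has leading coefficient $\pm1$ and constant term $2$, and all its roots have modulus $2^{1/b}$. Its degree $a-M$ must therefore equal $b$. Now $2a+b\le3M$ gives $M\ge3b$, so $a\ge4b$, contrary to hypothesis.

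Hence $b=M$, and so $a=M$, $f=z^b$ and $f^*=1$. Then \eqref{eq:cong} gives $g=z^b+1$, that is, $t=s+1$.
\end{proof}

\section{Primitive point actions with many simple factors} \label{sec:many}

\begin{Pro} \label{prop:k}
Under Hypothesis~\ref{hyp}, $k$ is bounded.
\end{Pro}

\begin{proof}
Suppose that $k\to\infty$. By Theorem~\ref{thm:BPP}(ii), $G$ has type SD, CD or TW. Moreover, $N_P$ is trivial or a product of at most three diagonal copies of $T$. In particular, $v$ is a power of $|T|$ with $|T|^{k-3}\le v\le|T|^k$.

We first note that $C_G(T_1)$ is transitive on points. For types SD and CD, the subgroup $T_2\times\cdots\times T_k$ is already transitive. For type TW, the normaliser of $T_1$ in $G_P$ induces all inner automorphisms of $T_1$ (see~\cite{Baddeley}). So $G_PC_G(T_1)$ contains $T_1$, and hence contains $N$.

It follows that a non-identity element of $T_1$ fixes no point, and maps either every point or no point to a collinear point. Suppose that the first alternative always holds. Then the orbit of $P$ under each $T_i$ lies on a unique line, and $G_P$ permutes these lines. Flag-transitivity gives $t+1\le k$, which contradicts $t+1>v^{1/5}$. So Lemma~\ref{lem:basic}(v) applies. Since $st+1\equiv1-s^2\pmod{s+t}$, we obtain
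\begin{equation} \label{eq:div}
s+t\mid v\qquad\text{and}\qquad s+t\mid s^2-1.
\end{equation}

For $I\subseteq\{1,\ldots,k\}$, let $\pi_I$ be the projection of $N$ onto $\prod_{i\in I}T_i$. The kernel of $\pi_I$ has $h_I=|T|^{|I|}/|\pi_I(N_P)|$ orbits on points, all of the same size, and $h_I$ is a power of $|T|$. Each of these orbits has at most $(k|T|)^{|I|}$ images under $G$. If $|I|$ is bounded then this number is $v^{o(1)}$, whereas $(s+1)(t+1)/(s+t)>\frac12v^{1/5}$. Lemma~\ref{lem:equi} therefore shows that
\begin{equation} \label{eq:meets}
\text{if $|I|$ is bounded, then $\ell$ meets each orbit of $\ker\pi_I$ in $(s+1)/h_I$ points.}
\end{equation}

Taking $|I|=4$, we see that $|T|$ divides $s+1$. By \eqref{eq:div}, every prime divisor of $s+t$ then divides $s+1$. Also $s-1\equiv2\pmod4$, because $4$ divides $|T|$. So \eqref{eq:div} implies that $s+t$ divides $2(s+1)$. As $t>1$, this forces $t=s+2$.

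Let $X=N_\ell$, and suppose that $X$ has $w$ orbits on $\ell$. Since $X$ is normal in $G_\ell$, the number $w$ divides $s+1$. The number of $N$-orbits on flags is $w$ times the number of $N$-orbits on lines. It is also the number of $N_P$-orbits on the lines through $P$, which divides $t+1$. Hence $w$ divides $\gcd(s+1,t+1)=2$. By \eqref{eq:meets}, $X$ has at most two orbits on the set of orbits of $\ker\pi_I$. Therefore
\begin{equation} \label{eq:proj}
|\pi_I(N):\pi_I(X)|\le2|N_P|\qquad\text{whenever $|I|$ is bounded.}
\end{equation}

Choose a maximal family of disjoint pairs $\{i,j\}$ such that $X$ does not project onto $T_i\times T_j$. A subgroup of a direct power of $T$ that projects onto every pair of factors is the whole power. Since $v=(s+1)^3$, we have $|X|\le(s+1)|N_P|\le|T|^{k/3+3}$, so our family covers all but at most $k/3+3$ of the indices. In particular, its size is unbounded. Let $I$ be the union of a fixed number $n$ of the pairs, and let $m(T)$ be the least index of a proper subgroup of $T$. Then \eqref{eq:proj} gives $m(T)^n\le2|N_P|$. For type TW this fails when $n=1$. For types SD and CD, Theorem~\ref{thm:BPP}(ii) implies that $m(T)\ge|T|^\epsilon$, so it fails when $n\ge4/\epsilon$.
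\end{proof}

In type TW, the group $T$ is a section of $\Sym_k$ (see~\cite{Baddeley}), so this type cannot occur when $k$ is bounded and $v\to\infty$. From now on $k$ is fixed, $|T|\to\infty$, and
\begin{equation} \label{eq:out}
|G:N|\le|\Out(T)|^kk!=(\log|T|)^{O(1)}.
\end{equation}

\section{Simple factors of large degree or rank} \label{sec:rank}

Suppose that $G$ has type AS or PA. The point set is then $\Omega^k$, where $\Omega$ carries a primitive almost simple group $H$ with socle $T$. We may take $N_P=S^k$, where $S=T_\omega$ for some $\omega\in\Omega$. Flag-transitivity gives $|G_P|\ge t+1>v^{1/5}$, so by \eqref{eq:out},
\begin{equation} \label{eq:large}
|S|\ge|T|^{1/6-o(1)}.
\end{equation}
The following argument plays \eqref{eq:large} against the bound on fixed points, as is done with explicit constants in~\cite{BFL} for almost simple classical groups.

\begin{Pro} \label{prop:rank}
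Under Hypothesis~\ref{hyp}, $T$ is neither an alternating group of unbounded degree nor a classical group of unbounded dimension.
\end{Pro}

\begin{proof}
Suppose otherwise. By Theorem~\ref{thm:BPP}(ii) and Section~\ref{sec:many}, $G$ has type AS or PA. For $1\ne y\in S$, apply Theorem~\ref{thm:BPP}(i) to $(y,1,\ldots,1)\in N$. The proportion of points that it fixes is
\begin{equation} \label{eq:fpr}
\frac{|y^T\cap S|}{|y^T|}<|\Omega|^{-1/5}.
\end{equation}
In particular, $|\Omega|<|y^T|^5$.

Let $T=\Alt_d$ with $d\to\infty$. A primitive group of degree $d$ not containing $\Alt_d$ has order less than $4^d$~\cite{PS}. So by \eqref{eq:large}, $S$ is the stabiliser of a subset or of a partition, and it contains a non-identity element moving at most four letters. Thus $|\Omega|<d^{20}$. Partition stabilisers have exponential index, so $\Omega$ consists of the subsets of some bounded size. A $3$-cycle fixes a proportion $1-o(1)$ of these, contrary to \eqref{eq:fpr}.

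Let $T$ be classical of dimension $d\to\infty$ over $\mathbb{F}_q$. We use Aschbacher's theorem, together with the orders of the subgroups in its classes \cite[Chapters~3--5]{KL}. The members of $\mathcal{C}_6$, $\mathcal{C}_7$ and $\mathcal{S}$ have order $q^{o(d^2)}$, so \eqref{eq:large} excludes them. In classes $\mathcal{C}_2$, $\mathcal{C}_3$ and $\mathcal{C}_4$, it bounds the number of summands, the degree of the field extension, and the dimension of the smaller tensor factor, respectively. In these cases, and in the remaining classes $\mathcal{C}_1$, $\mathcal{C}_5$ and $\mathcal{C}_8$, the group $S$ contains a non-identity unipotent element whose fixed space has bounded codimension. Such an element has $q^{O(d)}$ conjugates, so $|\Omega|=q^{O(d)}$.

The same lists now show that $S$ is the stabiliser of a subspace or a pair of subspaces of bounded dimension or codimension, or an orthogonal subgroup of a symplectic group in characteristic $2$. So $S$ contains a classical group over $\mathbb{F}_q$ of dimension $d-O(1)$, of the same kind as $T$ (or orthogonal, in the last case). If $y$ is a long root element of this group, then $|y^T\cap S|\ge q^{-O(1)}|y^T|$. Since $|\Omega|\ge q^{d-O(1)}$, this contradicts \eqref{eq:fpr}.
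\end{proof}

\section{Point stabilisers in bounded rank} \label{sec:bounded}

In this section and the next, Hypothesis~\ref{hyp} holds with $k$ fixed and with $T$ of fixed Lie type over $\mathbb{F}_q$, where $q\to\infty$ is a power of a prime $p$ that may vary. We call a rational number {\em small} if its numerator and denominator are at most $q^{o(1)}$ in absolute value. For positive rationals we write $\alpha\approx\beta$ if $\alpha/\beta$ is small. A positive integer is {\em large} if it is at least $q^\epsilon$. After passing to a subsequence, every positive integer is small or large.

By \eqref{eq:out}, $|G:N|$ is small. Flag-transitivity therefore gives
\begin{equation} \label{eq:st}
s+1=\lambda\,|N_\ell:N_{P,\ell}|\qquad\text{and}\qquad t+1=\mu\,|N_P:N_{P,\ell}|,
\end{equation}
where $\lambda$ and $\mu$ are small positive integers.

\subsection{Algebraic subgroups}

Consider a semisimple algebraic group of fixed type over $\overline{\mathbb{F}}_p$, in a fixed faithful representation. A closed subgroup has {\em bounded complexity} if it is defined by polynomials of bounded degree. This property is preserved by conjugation and by arbitrary intersections, and all centralisers have it. By B\'ezout's theorem, such a subgroup has boundedly many connected components. We use the following results \cite[Theorems~0.2 and~0.5]{LP}.

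\begin{Thm}[Larsen and Pink] \label{thm:LP} \leavevmode
\begin{itemize}
\item[(i)] A finite subgroup $L$ of $\GL_d(\overline{\mathbb{F}}_p)$ has normal subgroups $L_3\le L_2\le L_1$ such that $L_3$ is a $p$-group, $L_2/L_3$ is an Abelian $p'$-group, $L_1/L_2$ is a direct product of simple groups of Lie type in characteristic $p$, and $|L:L_1|$ is bounded in terms of $d$.
\item[(ii)] Let $\bX$ be a simple adjoint algebraic group of fixed type. A finite subgroup $S$ of $\bX$ either lies in a proper closed subgroup of bounded complexity, or satisfies $(\bX_F)'\le S\le\bX_F$ for some Steinberg endomorphism $F$.
\end{itemize}
\end{Thm}

In (i), the number of simple factors of $L_1/L_2$ and their ranks are also bounded in terms of $d$. Indeed, for primes $r\ne p$, the elementary Abelian $r$-sections of $L$ have bounded rank.

The next lemma is a standard consequence of (ii); compare~\cite{LMS}.

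\begin{La} \label{lem:envelope}
There are a simply connected semisimple group $\bG$ of fixed type, a Steinberg endomorphism $\sigma$ with $\bG_\sigma/Z(\bG_\sigma)=N$, and a $\sigma$-stable subgroup $\bK$ of bounded complexity, such that $\bK_\sigma$ is the preimage of $N_P$. Either $N_P$ is parabolic or $\bK^\circ$ is reductive.
\end{La}

\begin{proof}
For types HS, SD and CD, take $\bK$ to be the product of $Z(\bG)$ and the appropriate diagonal subgroups. For types AS and PA, it suffices to treat the subgroup $S$ of $T$ and then take a direct power. Write $T=(\bX_\tau)'$ with $\bX$ adjoint, and apply Theorem~\ref{thm:LP}(ii).

Suppose that $(\bX_F)'\le S\le\bX_F$. As $\tau$ centralises $(\bX_F)'$, we have $\tau=F^j$ for some $j$ (see \cite[Section~2.5]{GLS}), and $j\le6$ by \eqref{eq:large}. Let $\bG$ be the direct product of $j$ copies of the simply connected cover of $\bX$, and let $\sigma$ apply $F$ to each coordinate and shift the coordinates cyclically. Then take $\bK$ to be generated by the diagonal subgroup and the preimage of $S$. It lies between the diagonal subgroup and its product with $Z(\bG)$.

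Otherwise, $S$ lies in a proper subgroup of $\bX$ of bounded complexity. Intersect all the images of this subgroup under the group generated by $\tau$ and by extensions of the elements of $H_\omega$ to abstract automorphisms of $\bX$. Inner and field automorphisms preserve the degrees of defining equations, and only boundedly many graph automorphisms are involved. So the intersection has bounded complexity. It meets $T$ in an $H_\omega$-invariant subgroup containing $S$, which is proper because its order is $o(|T|)$. By primitivity, this subgroup is $S$. Now take the preimage in the simply connected cover.

Finally, if $\bK^\circ$ is not reductive then $O_p(S)\ne1$. The Borel--Tits theorem and the maximality of $H_\omega$ then show that $S$ is parabolic.
\end{proof}

\subsection{Parabolic point stabilisers}

For maximal parabolic subgroups of classical groups, the following is proved for all $q$ in~\cite{BFL}.

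\begin{Pro} \label{prop:parabolic}
If $N_P$ is parabolic then, for large $q$, the conclusion of Theorem~\ref{thm:main} holds.
\end{Pro}

\begin{proof}
Let $W$ be the Weyl group of the $BN$-pair of $N$. Write $\mathsf{P}_I$ for the standard parabolic subgroup corresponding to a set $I$ of simple reflections, and let $N_P=\mathsf{P}_J$. Then $v=\sum_wq^{l(w)}$, where $w$ runs over the minimal coset representatives for $W/W_J$ and $l$ is a length function with positive integer weights. Every subdegree is a subsum. So
\[
n_1=s(t+1)\qquad\text{and}\qquad n_2=s^2t
\]
are given by fixed polynomials in $q$, with non-negative coefficients and sum $v-1$.

We have $s=\frac12\big(n_1-\sqrt{n_1^2-4n_2}\big)$ and $n_2/n_1^2\to0$. Expanding the square root in powers of $1/q$ shows that $s$ differs by $o(1)$ from a fixed polynomial in $\mathbb{Q}[q]$. Being an integer, $s$ equals this polynomial for large $q$. Likewise, the integer $t=n_1/s-1$ is a fixed polynomial in $q$.

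As $n_1(0)=n_2(0)=0$, we have $s(0)=0$. The lowest non-zero coefficient of $s^2t$ is positive, so $t(0)\ge0$. Hence $n_1$ vanishes at $0$ to lower order than $n_2$, and so $n_1$ contains all the terms of lowest degree in $v-1$. Such a term comes from a simple reflection $j\notin J$. Thus $P$ is collinear with another point of its orbit under $\mathsf{P}_{\{j\}}$. This group is $2$-transitive on the orbit, which therefore lies on a unique line. We may take this line to be $\ell$, and then $N_\ell=\mathsf{P}_I$ for some $I$ containing $j$.

Let $f=|\mathsf{P}_I:\mathsf{P}_{I\cap J}|$ and $g=|\mathsf{P}_J:\mathsf{P}_{I\cap J}|$. Like $v$, these are monic palindromic polynomials in $q$ with non-negative coefficients. In \eqref{eq:st}, the small integers $\lambda$ and $\mu$ are now fixed rational functions of $q$, so they are constant. Since $s(0)=0$ we have $\lambda=1$, and since $v$ is monic we have $\mu=1$. Let $a=\deg f$ and $b=\deg g$. The polynomial $st+1=v/f$ is palindromic of degree $a+b$, so
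\[
(f-1)(g-1)+1=(f-q^a)(g-q^b)+q^{a+b}.
\]
This rearranges to
\[
(f-1-q^a)(q^b-1)+(g-1-q^b)(q^a-1)=0.
\]
Both summands are non-negative, so $s=q^a$ and $t=q^b$. Putting $q=1$ in the identity $v=(1+q^a)(1+q^{a+b})$ gives $|W:W_J|=4$.

If $k>1$, then $k=2$ and $T$ has rank one, so $v=(1+q^c)^2$ for some $c$. This is not of the required form. Hence $W$ is irreducible, and $(W,W_J)$ has type $(\mathrm{A}_3,\mathrm{A}_2)$ or $(\mathrm{B}_2,\mathrm{A}_1)$. In the first case $N=\PSL_4(q)$ is $2$-transitive on points, which is impossible. In the second, $N$ is $\PSp_4(q)$, $\PSU_4(q)$ or $\PSU_5(q)$, and $N_P$ and $N_\ell$ are its two standard maximal parabolic subgroups. As $\mu=1$, the group $N$ is flag-transitive, and so $\cQ$ is its building.
\end{proof}

\section{Reductive point stabilisers} \label{sec:reductive}

Suppose now that $\bK^\circ$ is reductive. Let $\Gamma=\bG_\sigma$ act on $\cQ$ through $N$, and define $K$, $L$, $B$ and $e$ as in Lemma~\ref{lem:flag}. Thus $K=\bK_\sigma$, and by \eqref{eq:st} we have $s+1\approx|L:B|$ and $t+1\approx|K:B|$.

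\subsection{Order polynomials}

Let $z$ be the common absolute value of the eigenvalues of $\sigma$ on the character group of a $\sigma$-stable maximal torus. Then $q$ is a fixed power of $z$. Either $z$ is a power of $p$, and we put $\rho=1$; or $p\le3$ and $z$ is an odd power of $\sqrt p$, and we put $\rho=\sqrt p$. In both cases $z/\rho$ is an integer. We use the ring $R$ of Section~\ref{sec:poly}, writing $z$ both for the variable and for its value.

Let $\bH$ be a $\sigma$-stable subgroup of bounded complexity. The order formula for connected groups (see \cite[Chapter~24]{MT}) gives
\begin{equation} \label{eq:order}
|\bH_\sigma|=c_{\bH}\Psi_{\bH}(z).
\end{equation}
Here $c_{\bH}$ is a bounded positive integer, and $\Psi_{\bH}$ is a monic cyclotomic element of $R$ of degree $\dim\bH$, so there are only finitely many possibilities for it. Its order of vanishing at $0$ is the dimension of a maximal unipotent subgroup of $\bH$.

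\begin{La} \label{lem:v}
The number $v$ is the value at $z$ of a fixed cyclotomic polynomial. This polynomial has leading coefficient $1/c$ for a positive integer $c$, and it vanishes at $0$ to order at least one third of its degree. In particular, $p$ divides $v$, and so $p$ does not divide $s$.
\end{La}

\begin{proof}
By \eqref{eq:order}, $v=\Psi_{\bG}(z)/c_{\bK}\Psi_{\bK}(z)$. This is a polynomial because it takes infinitely many integer values. Let $\bG$ and $\bK^\circ$ have ranks $r$ and $r'$, and maximal unipotent subgroups $\mathbf{U}\ge\mathbf{U}'$ of dimensions $n$ and $n'$. The polynomial has degree $2(n-n')+(r-r')$, and vanishes to order $n-n'$. In a connected reductive group, the derived group of a maximal unipotent subgroup is the product of the root subgroups for the non-simple positive roots. Hence
\[
n-r=\dim[\mathbf{U},\mathbf{U}]\ge\dim[\mathbf{U}',\mathbf{U}']\ge n'-r',
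\]
so $r-r'\le n-n'$, as required. For the last assertion, note that $v\equiv1\pmod s$.
\end{proof}

We may {\em refine} $z$, that is, replace it by a fixed root of itself that is again a power of $p$ (or of $\sqrt p$, if $p\le3$), and adjust $\rho$ accordingly. Monic cyclotomic polynomials remain so, and Lemma~\ref{lem:v} remains true.

Say that a positive integer has {\em cyclotomic size} if it is $\approx\Psi(z)$ for a fixed cyclotomic $\Psi\in R$. Coprime fixed polynomials have values with bounded greatest common divisor. So the least common multiple of boundedly many integers of cyclotomic size has cyclotomic size.

Call an element of $R$ {\em small} if it has bounded degree and small coefficients as a polynomial in $z/\rho$. The last part of the next lemma is a simple form of Runge's method.

\begin{La} \label{lem:division}
Let $F,E\in R$ be small, with $E\ne0$. For large $q$, the following hold.
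\begin{itemize}
\item[(i)] If $F(z)=0$, then $F=0$.
\item[(ii)] If $F(z)/E(z)$ has small denominator, then $E$ divides $F$ and the quotient is small.
\item[(iii)] Suppose that $F(z)$, $E(z)$ and $n$ are integers with $n\equiv F(z)\pmod{E(z)}$ and $|n|\le q^{-\epsilon}|E(z)|$. Then $n$ is the value at $z$ of a small polynomial.
\end{itemize}
\end{La}

\begin{proof}
A non-zero small polynomial of degree $d$ has absolute value $z^{d+o(1)}$ at $z$, which gives (i). Write $F=EF_1+F_0$ with $\deg F_0<\deg E$. Both $F_1$ and $F_0$ are small. Put $n=0$ in case (ii). In both (ii) and (iii), the rational number
\[
\frac{n-F_0(z)}{E(z)}=\frac{n-F(z)}{E(z)}+F_1(z)
\]
has small denominator, and its absolute value is at most a fixed negative power of $q$. So it is zero, and $n=F_0(z)$. In case (ii), part (i) then gives $F_0=0$.
\end{proof}

\begin{La} \label{lem:commens}
Suppose that $p^a\le q^{O(1)}$ and that $\gcd(p^a-1,|\Gamma|)$ is large. Then, after refining $z$, the number $p^a$ is a fixed power of $z$.
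\end{La}

\begin{proof}
The $p'$-part of $|\Gamma|$ divides $(q^m-1)^m$ for some fixed $m$. Hence $\gcd(p^a-1,q^m-1)$ is large. It equals $p^b-1$, where $p^a$ and $q^m$ are both powers of $p^b$, and so they are bounded powers of $p^b$.
\end{proof}

\subsection{The line stabiliser}

The next result takes the place of primitivity on lines.

\begin{Pro} \label{prop:size}
After refining $z$, at least one of $s+1$ and $|B|$ has cyclotomic size.
\end{Pro}

\begin{proof}
For each point $P'$, the group $K\cap\Gamma_{P'}$ has the form $(\bK\cap\bK^y)_\sigma$ with $y\in\Gamma$. By \eqref{eq:order}, its order takes boundedly many values, each of cyclotomic size. Lemma~\ref{lem:flag}(i) therefore shows that
\begin{equation} \label{eq:Be}
|B|/e\ \text{ has cyclotomic size.}
\end{equation}
So we may assume that $e$ is large. Since $e$ divides $s$, it is coprime to $p$ and to $|L:B|$.

{\em Step 1: the structure of $L$.} Take $L_3\le L_2\le L_1$ as in Theorem~\ref{thm:LP}(i), and put $Y=L_1/L_2$. Consider a simple factor of $Y$, defined over $\mathbb{F}_{q_i}$ say. If $q_i$ is small then the factor has small order. If $q_i$ is large then Lemma~\ref{lem:commens} applies, because $q_i-1$ divides a bounded multiple of the order of the factor. So we may refine $z$ in such a way that each large $q_i$ is a fixed power of $z$. For a large Suzuki or Ree factor we arrange the same for $\sqrt{q_i}$. Then $|Y|$ has cyclotomic size.

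Let $A$ be a Hall $p'$-subgroup of $L_2$, so that $A$ is Abelian, and put $X=C_L(A)$. The Frattini argument gives $L=L_3N_L(A)$. Also $|N_L(A):X|$ is bounded, because $N_L(A)/X$ faithfully permutes the weight spaces of $A$ in our fixed representation. Hence $L_3X$ is a normal subgroup of bounded index in $L$. In particular, the image of $X\cap L_1$ in $Y$ contains every simple factor, except perhaps some of bounded order. It follows that $Z(X)\cap L_2$ has bounded index in $Z(X)$. Therefore
\begin{equation} \label{eq:A}
|Z(X)|_{p'}\approx|A|\qquad\text{and}\qquad|L|_{p'}\approx|A|\,|Y|_{p'}.
\end{equation}

{\em Step 2: tori of $L$ that lie in $B$.} Write $|\Gamma|\approx|\Gamma|_p\prod_\Phi\Phi(z)^{a_\Phi}$. Here $\Phi$ runs over the irreducible factors in $R$ of the order polynomial that do not vanish at $0$, normalised to have coprime integer coefficients in $z/\rho$ and positive leading coefficient. For a divisor $n$ of $|\Gamma|$, put $n_\Phi=\gcd(n,\Phi(z)^{a_\Phi})$. The numbers $\Phi(z)$ have bounded pairwise common divisors, so $n\approx n_p\prod_\Phi n_\Phi$. Thus $n$ has cyclotomic size if and only if, up to small factors, $n_p$ is a power of $z/\rho$ and each $n_\Phi$ is a power of $\Phi(z)$.

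Let $\Phi$ be such that $e_\Phi$ is large. There is at least one such $\Phi$. We claim that
\begin{equation} \label{eq:claim}
|B|_\Phi\approx|L|_\Phi,\ \text{ and $B$ contains an $L$-conjugate of $A$.}
\end{equation}
By the existence of Sylow tori~\cite{BM}, the product of the large simple factors of $Y$ has an Abelian $p'$-subgroup $Y_0$ with $|Y_0|_\Phi\approx|Y|_\Phi$. Let $D$ be a Hall $p'$-subgroup of the preimage of $Y_0$ in $X\cap L_1$. Then $A$ is central in $D$ and $D/A\cong Y_0$. So $D$ is nilpotent, and $|L:D|_\Phi$ is small.

It follows that $e$ does not divide $|L:D|$. Choose a prime $r$ with $e_r>|L:D|_r$, and let $D_r$ be the Sylow $r$-subgroup of $D$. As $r$ does not divide $|L:B|$, we may conjugate in $L$ to assume that $D_r\le B$. If $D_r$ fixed a point of $\ell\setminus\{P\}$, then the length of the $B$-orbit of that point would have $r$-part at most $|B:D_r|_r=|L:D|_r<e_r$. This contradicts the definition of $e$. So $P$ is the only point of $\ell$ fixed by $D_r$. Since $D$ normalises $D_r$, we conclude that $D\le B$. This proves \eqref{eq:claim}.

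{\em Step 3: conclusion.} By \eqref{eq:claim}, we may assume that $A\le B$. Suppose first that $X\not\le B$. Lemma~\ref{lem:flag}(ii) gives $C_K(X)\le L$. As $C_K(X)$ centralises $A$, it lies in $X$, and so
\[
A\le C_K(X)\le Z(X).
\]
But $C_K(X)=(\bK\cap C_{\bG}(X))_\sigma$, so its order has cyclotomic size by \eqref{eq:order}. By \eqref{eq:A}, the same is true of $|A|$, and hence of $|L|_{p'}$. Now $|B|_\Phi\approx|L|_\Phi$ if $e_\Phi$ is large, $|B|_\Phi\approx(|B|/e)_\Phi$ if $e_\Phi$ is small, and $|B|_p=(|B|/e)_p$. Together with \eqref{eq:Be}, this shows that $|B|$ has cyclotomic size.

Suppose finally that $X\le B$. Then $L_3B$ has bounded index in $L$, so $s+1\approx p^a$, where $p^a$ is the length of the $L_3$-orbit of $P$. This orbit is a $B$-invariant subset of $\ell$, so $e$ divides $p^a-1$. Since $e$ is large and divides $|\Gamma|$, Lemma~\ref{lem:commens} shows that $s+1$ has cyclotomic size after a further refinement of $z$.
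\end{proof}

\begin{Pro} \label{prop:polys}
For large $q$, the parameters $s$ and $t$ are the values at $z$ of small polynomials for which $s+1$, $t+1$ and $st+1$ are cyclotomic. Moreover, $(s+1)(st+1)$ is the polynomial of Lemma~\ref{lem:v}.
\end{Pro}

\begin{proof}
Suppose first that $|B|$ has cyclotomic size. Since $t+1\approx|K|/|B|$, Lemma~\ref{lem:division}(ii) shows that $t$ is the value of a small polynomial. Now
\[
s=(v-1)-ts(s+1).
\]
Substituting this equation into itself twice gives $s\equiv F(v,t)\pmod{t^3}$ for a fixed polynomial $F$ with integer coefficients. As $s\le t^2$ and $t$ is large, Lemma~\ref{lem:division}(iii) shows that $s$ is the value of a small polynomial.

If instead $s+1$ has cyclotomic size, then $s$ is the value of a small polynomial. So is the integer $t=(v-1-s)/(s^2+s)$, by Lemma~\ref{lem:division}(ii).

In either case, $v=(s+1)(st+1)$ is an identity in $R$, by Lemma~\ref{lem:division}(i). Hence $s+1$ and $st+1$ are cyclotomic. Finally, the number $|K|/(t+1)$ has small denominator by \eqref{eq:st}. So the polynomial $t+1$ divides $\Psi_{\bK}$, and it is cyclotomic too.
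\end{proof}

\begin{Pro} \label{prop:reductive}
For large $q$, the group $\bK^\circ$ is not reductive.
\end{Pro}

\begin{proof}
Otherwise, take the polynomials of Proposition~\ref{prop:polys}. They are small, and their values are large and satisfy $s\le t^2$. So they are non-constant, with $\deg s\le2\deg t$. Lemma~\ref{lem:v} and Proposition~\ref{prop:poly} now give $t=s+1$. Then $16st(st+1)\equiv-3\pmod{2s+1}$, so $2s+1$ divides $3$ by Lemma~\ref{lem:basic}(iii). This is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}} \label{sec:proof}

If the theorem is false, then there is a sequence of counterexamples $(\cQ,G)$ with $v\to\infty$. By \cite[Corollary~1.5]{BGPP}, a quadrangle with an affine, point-primitive, line-transitive group has order $(3,5)$ or $(15,17)$. So we may assume Hypothesis~\ref{hyp}. By Proposition~\ref{prop:k}, we may assume that $k$ is fixed and $|T|\to\infty$. By Proposition~\ref{prop:rank} and the Classification of Finite Simple Groups, we may then assume that $T$ has fixed Lie type over $\mathbb{F}_q$, with $q\to\infty$. Lemma~\ref{lem:envelope} and Proposition~\ref{prop:reductive} show that $N_P$ is parabolic. Proposition~\ref{prop:parabolic} now shows that infinitely many terms of the sequence are not counterexamples, a contradiction. \qed

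\section{Discussion and open problems} \label{sec:discussion}

Two things separate Theorem~\ref{thm:main} from Kantor's conjecture. The first is the constant $v_0$. Our argument compares powers of $q$ with quantities of size $q^{o(1)}$, and we have made no attempt to say where these comparisons become valid. Lemma~\ref{lem:flag} holds for every $q$, however, and it could be combined with the lists of candidate point stabilisers in~\cite{BFL}.

\begin{Prob}
Show that the quadrangles of orders $(3,5)$ and $(15,17)$ in Kantor's conjecture are the only ones with a flag-transitive, point-primitive group that are neither classical nor dual classical.
\end{Prob}

The second is primitivity on points. Apart from giving access to the O'Nan--Scott Theorem, its main role above is to make the point stabiliser algebraic, and with it every two-point stabiliser. For a group that is imprimitive on both points and lines, we do not know how to show that any of the relevant orders has cyclotomic size. Even the following case is left open here.

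\begin{Prob}
Show that, with finitely many exceptions, a thick finite generalised quadrangle with an almost simple flag-transitive group is classical or dual classical.
\end{Prob}

\end{document}
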